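\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}

\title[GL and CS]{GL and CS: gap labels of tilings with rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

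\begin{document}

\begin{abstract}
We study gap labelling for tilings of $\R^d$ that have finite local
complexity with respect to rigid motions. For three-dimensional tilings
with finitely many tile orientations, the gap labels are known to be the
integer combinations of patch frequencies. We show that this fails, by an
arbitrarily large factor, when infinitely many orientations occur. For
every $q$ we construct a primitive substitution tiling of $\R^3$, strictly
ergodic under translations, with a gap label whose order modulo the
frequency module is divisible by $q$. This label is a Chern--Simons
invariant.

In the other direction, we prove that for $d\geq3$ every tiling space
invariant under rigid motions satisfies gap labelling up to a finite
factor. The proof combines the cohomology of algebraic groups over number
fields with the amenability of $\R^d$. In dimension three we bound the
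factor by means of the torsion in $K_3(F)$, where $F$ is a number field over
which the rotations are defined. For our examples the bound is attained up
to a factor of eight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{What is GL for tilings with rotations?\nopunct}

Let $\Omega$ be the hull of a tiling of $\R^d$. On a spectral gap of a
Hamiltonian modelled on the tiling, the integrated density of states is the
trace of an element of $K_0(C(\Omega)\rtimes\R^d)$. These traces are called
gap labels. Bellissard's gap-labelling conjecture \cite{BHZ00} identifies
them with the integer combinations of the frequencies of patches.

If there are finitely many local configurations up to translation, the
problem is one about Cantor $\Z^d$-systems. It is then solved for
$d\leq3$, the case $d=3$ being due to Bellissard, Kellendonk and Legrand
\cite{BKL01}. Arguments for all $d$ appeared in \cite{KP03,BO03,BBG06};
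see \cite{LRT24,Ma26} for a difficulty in them concerning the integrality
of the Chern character. In any event the conjecture holds up to a factor
which depends only on $d$ \cite{ADRS21}. Matui \cite{Ma26} recently
formulated the problem for ample groupoids, under the name GL. He proved it
up to a factor of two for free actions of $\Z^4$, of $\Z^5$, and of poly-$\Z$
groups of Hirsch length three.

Many tilings have finitely many local configurations only up to rigid
motion. The basic examples are the pinwheel tiling of the plane \cite{Ra94}
and the quaquaversal tiling of space \cite{CR98}, in which the orientations
of the tiles are equidistributed. Patch frequencies are still defined, and
they are still measures of clopen sets in the unit space of an ample
groupoid. The topology of hulls invariant under rotations has been studied
in \cite{BG03,BDHS10,HW21}. Moustafa \cite{Mo09,Mo10} proved gap labelling
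for the pinwheel tiling, using the crossed product by the group of rigid
motions, and asked whether this is a general fact. We know of no published
gap-labelling theorem for tilings with infinitely many orientations in
dimension three or more.

In this paper we keep Bellissard's algebra $C(\Omega)\rtimes\R^d$. Thus the
Hamiltonians need not commute with rotations. We write $\cL(\Omega)$ for the
group of gap labels and $\cF(\Omega)$ for the frequency module. One always has
$\cF(\Omega)\subset\cL(\Omega)$, and GL is the assertion that they are equal.

\subsection{What is CS?\nopunct}

A flat bundle has secondary characteristic classes with coefficients in
$\R/\Z$, introduced by Chern, Cheeger and Simons \cite{CS74,CS85}. For flat
$SO(3)$-bundles over closed $3$-manifolds the resulting numbers are
normalized sums of volumes of spherical tetrahedra. Cheeger and Simons
asked whether such numbers are always rational. Our arguments do not depend
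on the answer.

The relative orientations of the tiles define a flat $SO(d)$-bundle over a
tiling space. In dimension three, one can interpolate between the frames of
neighbouring tiles and take the winding number of the resulting field per
unit volume. This number is a gap label, and modulo patch frequencies it is a
Chern--Simons invariant. That winding numbers carry fermionic charge is
familiar from \cite{GW81}. That secondary invariants of flat bundles can be
expressed by traces on foliation algebras is known from \cite{DHK91,AAS14}.
The question is which values are compatible with Euclidean geometry. It is
not clear a priori that the winding number is even a rational combination
of frequencies.

\subsection{Main results and methods}

Our first result is that GL fails in dimension three, and that no factor
depending only on the dimension can repair it. For every multiple $q$ of
$12$, Theorem \ref{main} gives a primitive substitution tiling space $\Omega$
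in $\R^3$, with finite local complexity up to rigid motions, on which the
translation action is free, minimal and uniquely ergodic, and for which
\[
q\ \text{ divides the exponent of }\ \cL(\Omega)/\cF(\Omega).
\]
The offending label is the integrated density of states of a tight-binding
Hamiltonian of finite range in one of its gaps (Remark \ref{hamiltonian}).

Our second result is that nothing worse can happen, in any dimension
$d\geq3$. By Theorem \ref{finite}, for every tiling space $\Omega$ that is
invariant under rigid motions and has finite local complexity up to rigid
motions, there is an integer $m\geq1$ such that
\[
\cF(\Omega)\subset\cL(\Omega)\subset\frac1m\cF(\Omega).
\]
No minimality, ergodicity or self-similarity is assumed, and the tilings
may have symmetries.

Our third result shows that in dimension three the factor is arithmetic.
Suppose that the relative orientations have entries in a number field
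$F\subset\R$, and let $w(F)$ be the order of the torsion subgroup of the
indecomposable $K_3$ of $F$. By Theorem \ref{K3} one may take
$m=2w(F)^2$, and one may take
\[
m=4w(F)
\]
if no tiling has a rotational symmetry. For $F=\Q(\sqrt3)$, the field of the
quaquaversal rotations, $w(F)=24$, so that only the primes $2$ and $3$ can
appear. For the examples of Theorem \ref{main} we have $4w(F)=8q$.

The upper bounds are proved as follows. Up to bounded torsion, the
cohomology of $\Omega$ is generated by that of $\Omega/SO(d)$, which gives
frequencies, and by classes coming from $SO(d)$. The latter have canonical
real representatives, the Chern--Simons forms, and these vanish along
translation orbits. To make them rational we deform the holonomy into a
number field and add classes of the discrete group $SO_d(F)$. By a theorem of
Borel and Yang, the added classes are invariant forms on a symmetric space.
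They have bounded primitives, and so their averages over $\R^d$ vanish.

The counterexamples are self-similar polycrystals containing columns with
$q$-fold symmetry. A marking along the axis of a column turns through the
angle $2\pi/q$ at $q$ congruent junctions. A full turn changes the count of
every small patch by a multiple of $q$, but it changes the winding number by
$\pm1$ modulo $q$. A congruence condition on the inflation factor prevents
the other patches from making up the difference.

The transversal of the translation action is here the product of a totally
disconnected space with $SO(d)$. Our results therefore do not decide GL for
Cantor $\Z^N$-systems. Nor do we treat the crossed product by all rigid
motions.

\section{Preliminaries}

\subsection{Tiling spaces}

Throughout, $d\geq3$, $K:=SO(d)$ and $G:=\R^d\rtimes K$. Fix a finite set
$\cA$ of prototiles, that is, labelled convex polytopes with nonempty
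interior. A tile is a pair $t=(a,g)\in\cA\times G$. It occupies the set $g(a)$,
and its orientation $\kappa_t\in K$ is the linear part of $g$. Thus tiles have
no symmetries. This can always be arranged by barycentric subdivision, which
does not change the hull. Mirror images count as different prototiles.

A tiling is a set of tiles that cover $\R^d$ and have disjoint interiors. Two
tilings are close if, after a small rigid motion, they agree on a large ball
about the origin. By a \emph{tiling space} we mean a nonempty closed
$G$-invariant set $\Omega$ of tilings with finite local complexity: up to $G$,
only finitely many pairs of intersecting tiles occur in $\Omega$. Such a
space is compact and metrizable. The space
\[
\Xi:=\{(a,T)\in\cA\times\Omega\mid(a,1)\in T\}
\]
is compact and totally disconnected, and $((a,T),g)\mapsto gT$ is a local
homeomorphism of $\Xi\times G$ onto $\Omega$. Passing from one tile of a tiling
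to another defines an ample groupoid $\cG$ with unit space $\Xi$. For a
function $f$ on $\Xi$ and a tile $t=(a,g)\in T$, we put $f(T,t):=f(a,g^{-1}T)$.

Let $\pi:\Omega\to\Omega/K$ be the quotient map, and let $o_T:K\to\Omega$ be the
orbit map $\kappa\mapsto\kappa T$. The stabilizer $K_T$ permutes freely the
tiles of $T$ containing the origin. Its order is therefore bounded
independently of $T$.

\subsection{GL}

Let $M(\Omega)$ be the space of translation-invariant probability measures on
$\Omega$. For $f\in C(\Xi,\Z)$ and $\mu\in M(\Omega)$, let $\nu(f)(\mu)$ be the
expected value of $\sum f(T,t)$, the sum being over the tiles with barycentre
in $[0,1)^d$. The frequency module is
\[
\cF(\Omega):=\nu(C(\Xi,\Z))\subset\Aff(M(\Omega)).
\]
It is the image of $H_0(\cG)$, as in \cite{Ma26}, normalized per unit volume.
Each $\mu$ also defines a dual trace $\tau_\mu$ on $C(\Omega)\rtimes\R^d$. The
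group of gap labels is
\[
\cL(\Omega):=\{\mu\mapsto\tau_{\mu,*}(c)\mid c\in K_0(C(\Omega)\rtimes\R^d)\}.
\]
In the uniquely ergodic case both groups are subgroups of $\R$.

The tilings with a barycentre at the origin form a transversal $\Xi\times K$
for the translation action. Reduction to it gives a unital $C^*$-algebra
$A_\Omega$, the algebra of tight-binding operators, which is Morita equivalent
to $C(\Omega)\rtimes\R^d$. As $A_\Omega$ contains $C(\Xi)$, we have
$\cF(\Omega)\subset\cL(\Omega)$.

\begin{definition}
We say that GL holds for $\Omega$ up to the factor $m$ if
$m\cL(\Omega)\subset\cF(\Omega)$. When $m=1$ we say that GL holds.
\end{definition}

\subsection{The Ruelle--Sullivan map}

For compact spaces we use \v{C}ech cohomology. A map from $\Omega$ to a manifold
is called smooth if it is smooth along $G$-orbits and all its derivatives are
continuous on $\Omega$. Every continuous map is homotopic to a smooth one.
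Hence every $y\in H^k(\Omega,\R)$ has the form $\varphi^*[\chi]$, with
$\varphi$ smooth and $\chi$ a closed form. Pulling $\chi$ back by
$x\mapsto\varphi(T-x)$, we obtain uniformly bounded closed forms $\chi_T$ on
$\R^d$, and we say that they represent $y$. For $k=d$, the function
\[
\RS(y)(\mu):=\int_\Omega\int_{[0,1]^d}\chi_T\ d\mu(T)
\]
depends only on $y$ \cite{KP06}. We extend $\RS$ by zero to the other degrees.

Connes' Thom isomorphism and the measured index theorem give, for any action
of $\R^d$ on a compact metrizable space,
\begin{equation}\label{index}
\cL(\Omega)=\RS\left(\ch_d(K^d(\Omega))\right);
\end{equation}
see \cite{Co81,MS06,KP06}. Here $\ch_d$ is the component of the Chern character
in $H^d(\Omega,\Q)$. The class $d!\ch_d$ is always integral. The class
$\ch_3$ is itself integral. For a map $U:\Omega\to SU(3)$ it is $\pm U^*[\eta]$,
where $\eta$ is the bi-invariant $3$-form on $SU(3)$ with
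$\int_{SU(2)}\eta=1$. This form represents a generator of $H^3(SU(3),\Z)$.

\begin{lemma}\label{base}
The space $\Omega/K$ has covering dimension $d$, and
\[
\RS(\pi^*H^d(\Omega/K,\Z))\subset\cF(\Omega).
\]
\end{lemma}

\begin{proof}
Let $S\subset\Omega/K$ be the closed set of tilings in which the origin lies on
the boundary of a tile. For a large open ball $V\subset\R^d$, the map
$\Xi\times V\to\Omega/K$ sending $((a,T),x)$ to $\pi(T-x)$ is open, surjective
and finite-to-one. Such maps preserve dimension. The preimage of $S$ is
locally the product of a clopen subset of $\Xi$ and a polyhedron of dimension
$d-1$. Hence $\dim\Omega/K=d$ and $\dim S=d-1$.

The complement of $S$ consists of the pairs $((a,T),x)$ with $x$ in the
interior of $a$. Since $H^d(S,\Z)=0$, the map
\[
C(\Xi,\Z)=H^d_c((\Omega/K)\setminus S,\Z)\longrightarrow H^d(\Omega/K,\Z)
\]
is surjective. The pullback to $\Omega$ of the class of $f$ is represented by
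forms supported in the interiors of the tiles, with integral $f(T,t)$ over $t$.
Its image under $\RS$ is $\nu(f)$.
\end{proof}

\subsection{CS}\label{CS}

Let $P$ be a flat principal $K$-bundle over a manifold $B$. In the flat local
trivializations, a bi-invariant form $\omega$ on $K$ defines a closed form
$\omega_P$ on $P$. If $\omega$ has positive degree, $\omega_P$ vanishes on
horizontal leaves. Recall that $H^*(K,\R)$ is the algebra of bi-invariant forms.
We use two classical facts.

\begin{enumerate}
\item[(CS1)] The classes $[\omega_P]$ are constant along a smooth path of flat
connections. Indeed, $K$ is semisimple, so its primitive classes are
transgressions of invariant polynomials of degree at least two. The variation
of the corresponding Chern--Simons forms is exact modulo terms containing the
curvature \cite[Section 3]{CS74}.
\item[(CS2)] Let $d=3$, and let $\omega$ be the bi-invariant $3$-form on $K$ with
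integral $2$. Up to sign, this is the transgression of $p_1$. There is a class
$\hat p_1$ in the third cohomology of the discrete group $SL_3(\R)$, with
coefficients in $\R/\Z$, whose pullback to $P$ through the holonomy is the
reduction of $[\omega_P]$ \cite{CS85}.
\end{enumerate}

We now attach a flat bundle to a tiling space $\Omega$. The group of relative
orientations is the subgroup $\Lambda\subset K$ generated by all
$\kappa_t^{-1}\kappa_{t'}$, where $t$ and $t'$ belong to a common tiling. We
regard it as a discrete group. Put
\[
\tilde\Omega:=\{(T,\kappa)\mid T\in\Omega,\ \kappa\in\kappa_t\Lambda
\text{ for }t\in T\}.
\]
Following one tile gives local sections of $\tilde\Omega\to\Omega$, and these
make it a principal $\Lambda$-covering. Since $\Omega$ is compact, this covering is
pulled back from a principal $\Lambda$-covering $\tilde B$ of a compact connected
manifold $B$ with boundary, by a smooth map $\varphi:\Omega\to B$. Let
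$\tilde\varphi:\tilde\Omega\to\tilde B$ be the equivariant lift, and set
\[
P:=(\tilde B\times K)/\Lambda,\qquad
\Phi:\Omega\to P,\quad\Phi(T):=[\tilde\varphi(T,\kappa),\kappa].
\]
Translations do not change orientations, so $\Phi$ maps translation orbits into
horizontal leaves. The map $o_T$ lifts to
$\kappa\mapsto(\kappa T,\kappa\kappa_t)$, and so
\begin{equation}\label{orbit}
o_T^*\Phi^*[\omega_P]=[\omega].
\end{equation}
Finally, $\pi_1(K)$ is finite. Hence $o_T^*$ kills every real class of positive
degree that is pulled back from the classifying space of a discrete group.

\section{GL up to a finite factor}

In this section we show that the classes contributed by the rotation group can
be chosen to be both rational and invisible to traces.

\begin{definition}
A class $u\in H^*(\Omega,\R)$ is \emph{negligible} if $\RS(u\cup y)=0$ for all
$y\in H^*(\Omega,\R)$. An integral or rational class is negligible if its real
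image is.
\end{definition}

The negligible classes form an ideal. If $\omega$ has positive degree, then
$\Phi^*[\omega_P]$ is represented by the zero form, and so it is negligible. To
find more such classes we need the following known fact; compare \cite{Gr91}.

\begin{lemma}\label{primitive}
Let $X$ be the symmetric space of a connected semisimple Lie group with finite
centre. Every invariant form $\zeta$ of positive degree on $X$ has a bounded
primitive.
\end{lemma}

\begin{proof}
Identify $X$ with the group $AN$ of an Iwasawa decomposition. Then $\zeta$ is a
cocycle in the complex $\bigwedge(\fa+\fn)^*$ of left-invariant forms. An
element of the open positive chamber acts semisimply on this complex, with
kernel $\bigwedge\fa^*$. By Cartan's formula the other eigenspaces are acyclic.
The component of $\zeta$ in $\bigwedge\fa^*$ is its restriction to $\fa$, which
is invariant under the Weyl group. An alternating form fixed by a reflection is
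killed by contraction with the reflected vector, and these vectors span $\fa$.
So this component is zero. Thus $\zeta$ has an $AN$-invariant primitive, and
such a form is bounded.
\end{proof}

We shall use the theorem of Borel and Yang \cite{BY94}. If $H$ is a connected,
simply connected, absolutely almost simple group over a number field $F$, then
restriction identifies the continuous real cohomology of $H(F\otimes_\Q\R)$
with the real cohomology of the discrete group $H(F)$. By van Est's theorem, the
former is the algebra of invariant forms on the symmetric space.

\begin{proposition}\label{arithmetic}
Let $F$ be a number field and put $\Delta:=SO_d(F)$. For every continuous map
$\psi:\Omega\to B\Delta$ and every $c\in H^k(\Delta,\R)$ with $k>0$, the class
$\psi^*c$ is negligible.
\end{proposition}

\begin{proof}
Let $X$ be the symmetric space of the connected group $SO_d(F\otimes_\Q\R)$. The
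homomorphism $\operatorname{Spin}_d(F)\to\Delta$ has finite kernel, and its
cokernel is abelian of exponent at most two. Hence it induces an injection on
real cohomology. The theorem of Borel and Yang applies to
$\operatorname{Spin}_d$; for $d=4$ we apply it to the two factors and use the
K\"unneth formula. It follows that $c$ is the class of an invariant form $\zeta$
on $X$. By Lemma \ref{primitive}, $\zeta=d\theta$ with $\theta$ bounded.

Up to homotopy, $\psi$ factors through a smooth map $\varphi'$ to a compact
manifold $B'$ with boundary. Choose a smooth equivariant map $s$ from the induced
$\Delta$-covering of $B'$ to $X$. For $T\in\Omega$, lift $x\mapsto\varphi'(T-x)$
to this covering and compose with $s$. We obtain maps $s_T:\R^d\to X$ with
uniformly bounded derivatives, and the forms $s_T^*\zeta$ represent $\psi^*c$. Let
$y\in H^{d-k}(\Omega,\R)$ be represented by $\chi_T$. By Stokes' theorem,
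\[
\int_{[0,R]^d}s_T^*\zeta\wedge\chi_T
=\int_{\partial[0,R]^d}s_T^*\theta\wedge\chi_T=O(R^{d-1})
\]
uniformly in $T$. The integral of the left side against $\mu\in M(\Omega)$ is
$R^d\RS(\psi^*c\cup y)(\mu)$. We conclude by letting $R\to\infty$.
\end{proof}

\begin{proposition}\label{lift}
For every $z\in H^k(K,\Q)$ with $k>0$, there is a negligible class
$u\in H^k(\Omega,\Q)$ such that $o_T^*u=z$ for all $T\in\Omega$.
\end{proposition}

\begin{proof}
Let $P\to B$ be as in Section \ref{CS}. The space $\Hom(\pi_1(B),K)$ is a real
algebraic set defined over $\Q$. Each of its components therefore contains a
point with real algebraic coordinates, and any two points of a component are
joined by a piecewise smooth path. So the holonomy of $P$ can be deformed into
$\Delta=SO_d(F)$ for some number field $F\subset\R$. Put
$P_\Delta:=(E\Delta\times K)/\Delta$. A bi-invariant form $\omega$ defines a real
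class $[\omega_\Delta]$ on $P_\Delta$. By (CS1), the deformation gives a map of
principal bundles $P\to P_\Delta$ which pulls $[\omega_\Delta]$ back to
$[\omega_P]$.

Choose a homogeneous basis $\omega^0=1,\omega^1,\dots,\omega^s$ of the
bi-invariant forms. The restriction from $P_\Delta$ to a fibre is surjective on
real cohomology, and hence on rational cohomology. Let $\bar u$ be a rational
class restricting to $z$. By the Leray--Hirsch theorem, its real image is
\[
\sum_{i=0}^sc_i\cup[\omega^i_\Delta],\qquad c_i\in H^*(\Delta,\R).
\]
Let $u$ be the pullback of $\bar u$ to $\Omega$. The terms with $i>0$ become
negligible because they contain the factor $\Phi^*[\omega^i_P]$. The term $c_0$
has degree $k>0$, and it becomes negligible by Proposition \ref{arithmetic}.
Finally, $o_T^*$ kills the terms in which $c_i$ has positive degree. By
\eqref{orbit}, the remaining terms give $z$.
\end{proof}

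\begin{theorem}\label{finite}
Let $\Omega$ be a tiling space in $\R^d$ with $d\geq3$. There is an integer
$m\geq1$ such that
\[
m\cL(\Omega)\subset\cF(\Omega).
\]
In particular, every gap label is a rational combination of patch frequencies.
\end{theorem}

\begin{proof}
By Proposition \ref{lift}, there are integral classes $u_0=1,u_1,\dots,u_s$ on
$\Omega$, of degrees $k_i$, such that $u_1,\dots,u_s$ are negligible and the
$o_T^*u_i$ form a basis of $H^*(K,\Q)$ which does not depend on $T$. They define a
morphism
\[
\bigoplus_{i=0}^s\Z[-k_i]\longrightarrow R\pi_*\Z
\]
in the derived category of sheaves on $\Omega/K$. On the stalk at $\pi(T)$ it
induces an injection $\Z^{s+1}\to H^*(K/K_T,\Z)$. The composite of this
injection with $H^*(K/K_T,\Z)\to H^*(K,\Z)$ has cokernel of bounded exponent. By
transfer, the kernel of the second map is killed by $|K_T|$, which is bounded as
well. So the cone of our morphism has finitely many nonzero cohomology sheaves,
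all killed by one positive integer. Its hypercohomology is then killed by an
integer $m_0\geq1$.

Thus every $y\in H^d(\Omega,\Z)$ satisfies
\[
m_0y=\sum_{i=0}^su_i\cup\pi^*y_i
\]
for some $y_i\in H^*(\Omega/K,\Z)$. By Lemma \ref{base},
$m_0\RS(y)=\RS(\pi^*y_0)\in\cF(\Omega)$. In view of \eqref{index}, we may take
$m=d!\,m_0$.
\end{proof}

\section{Dimension three}

In this section $d=3$. For a number field $F\subset\R$, put
\[
w(F):=2\prod_pp^{n_p},\qquad n_p:=\max\{n\geq0\mid\cos(2\pi/p^n)\in F\},
\]
where $p$ runs over the primes. This number is a multiple of $24$. If $F$ has
$r_2$ complex places, then
\begin{equation}\label{H3}
H_3(SL_3(F),\Z)\cong K_3^{\mathrm{ind}}(F)\cong\Z^{r_2}\oplus\Z/w(F).
\end{equation}
The first isomorphism combines homological stability \cite{HT09}, Suslin's
formula $H_3(SL(F),\Z)=K_3(F)/\{-1\}K_2(F)$ \cite{Su90}, and the computation of
Milnor $K$-theory by Bass and Tate. The torsion in the second was determined by
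Levine and by Merkurjev and Suslin \cite{Le89,MS90}; see \cite[Chapter VI]{We13}.

\begin{theorem}\label{K3}
Let $\Omega$ be a tiling space in $\R^3$ whose group of relative orientations lies
in $SO_3(F)$, where $F\subset\R$ is a number field.
\begin{enumerate}
\item GL holds for $\Omega$ up to the factor $2w(F)^2$.
\item If $K$ acts freely on $\Omega$, then GL holds up to the factor $4w(F)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $w=w(F)$, and let $\omega$ be as in (CS2). By \eqref{H3}, the homomorphism
$w\hat p_1:H_3(SL_3(F),\Z)\to\R/\Z$ lifts to a homomorphism to $\R$. Regard the
lift as a class $c\in H^3(SO_3(F),\R)$, and pull it back to $P$. The class
$w[\omega_P]-c$ vanishes modulo $\Z$, and so it is the image of an integral
class. Let $u\in H^3(\Omega,\Z)$ be the pullback of this integral class by $\Phi$.
By Proposition \ref{arithmetic}, $u$ is negligible. By \eqref{orbit}, $o_T^*u=2w$
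in $H^3(K,\Z)=\Z$.

Take $y\in H^3(\Omega,\Z)$. The function $n(T):=o_T^*y\in\Z$ is locally constant.
The class
\[
y':=2wy-n\cup u
\]
is killed by every $o_T^*$. Since $H^3(K/K_T,\Z)\to H^3(K,\Z)$ is injective, $y'$
restricts to zero on every $K$-orbit.

Let $\tilde K_T\subset SU(2)$ be the preimage of $K_T$. The orbit
$K/K_T=SU(2)/\tilde K_T$ has $H^1=0$ and $H^2\cong\Hom(\tilde K_T,\Q/\Z)$. Let $e$
be the least common multiple of the exponents of these finite groups. In the
Leray spectral sequence of $\pi$, the class $y'$ has zero image in $E_2^{0,3}$, the
group $E_2^{1,2}$ is killed by $e$, and $E_2^{2,1}=0$. Therefore
$ey'\in\pi^*H^3(\Omega/K,\Z)$. By Lemma \ref{base},
\[
2we\RS(y)=\RS(ey')\in\cF(\Omega).
\]
As $\ch_3$ is integral, GL holds up to the factor $2we$.

If $K$ acts freely, then $e=2$, which proves (2). In general $K_T$ is conjugate to
a subgroup of $\Lambda$. If it is cyclic of order $l$, then $\cos(2\pi/l)\in F$, and
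the exponent $2l$ divides $w$. If it is not cyclic, the exponent divides $12$.
Hence $e$ divides $w$, which proves (1).
\end{proof}

\section{Substitution tilings for which GL fails}

In this section $d=3$ and $q$ is a positive multiple of $12$. Put
$F:=\Q(\cos(2\pi/q))$, and let $\cO$ be its ring of integers. The field $F$
contains $\sin(2\pi/q)$ and $\sqrt3$, and $w(F)=2q$.

\subsection{Two substitutions}

Let $\rho$ be the rotation through $2\pi/q$ about the axis $\R e_3$. Let $\alpha$
and $\beta$ be the rotations through $\arccos(3/5)$ about $\R e_3$ and $\R e_1$.
Both have infinite order, and they generate a dense subgroup of $K$.

A \emph{cell} is a convex polytope in $Q:=[0,1]^3$ with nonempty interior and with
vertices in $F^3$. One cell is the wedge $W$, the prism of height one over the
triangle with vertices $0$, $e_1$, $\rho e_1$. Choose an integer $M$ and vectors
$v_0,v_1,v_2\in\Z^3$ so that the following three bodies are disjoint and lie in
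the interior of $[1,M]^3$:
\begin{itemize}
\item the \emph{column}, formed by the wedges
\[
W_{k,l}:=\alpha\rho^kW+le_3+v_0\qquad(k\in\Z/q,\ 0\leq l\leq q);
\]
\item the cubes $\alpha Q+v_1$ and $\beta Q+v_2$.
\end{itemize}
The column is a prism over a regular $q$-gon, with $q+1$ layers. The $q$ points
of its axis at which two layers meet are called its \emph{junctions}. Cut the
rest of $[1,M]^3$ along the planes of the unit grid and the facet planes of these
bodies. Each piece is an integer translate of a cell, and we give it the
orientation $1$. We call the resulting dissection of $[1,M]^3$ the \emph{block}.

By Dirichlet's unit theorem there is a unit $\lambda\in\cO$ such that
$\lambda>M+1$ and $|\iota(\lambda)|<1$ for all other embeddings $\iota$ of $F$.
The standard subdivision of a cell $a$ is
\[
\lambda a=\bigcup_v(a_v+v),\qquad a_v:=(\lambda a-v)\cap Q,
\]
where $v\in\Z^3$ runs over the vectors for which $a_v$ has nonempty interior.

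Our prototiles are cells, either marked or unmarked. For $\ep\in\{0,1\}$, define a
substitution $\sigma_\ep$ with inflation factor $\lambda$ as follows.
\begin{enumerate}
\item A cell other than $Q$ is given its standard subdivision. A child $a_v+v$ is
marked if and only if $a$ is marked and $v\in\Z e_3$.
\item The cell $Q$ is given its standard subdivision, with the unit cubes in
$[1,M]^3$ replaced by the block. The marked children are the wedges $W_{\ep l,l}$,
$0\leq l\leq q$.
\end{enumerate}
Let $\cA$ be the set of prototiles that descend from $Q$. A \emph{supertile} is the
image of a tile under a composite of $\sigma_0$'s and $\sigma_1$'s.

The two substitutions differ only in the marks of the column. We call the column
straight for $\sigma_0$ and twisted for $\sigma_1$. The descendants of a wedge that
meet the axis of its column have this axis as an edge, with dihedral angle
$2\pi/q$. They are marked precisely when the wedge is marked. In particular $Q$ is
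never marked. Since the block lies in the interior of $\lambda Q$, a tile meeting the
boundary of a supertile has the same orientation as that supertile.

The next proof is the usual finiteness argument for Pisot numbers; compare
\cite{FR08}.

\begin{lemma}\label{FLC}
The set $\cA$ is finite. Up to rigid motion, only finitely many pairs of
intersecting tiles occur in supertiles.
\end{lemma}

\begin{proof}
Describe $Q$ and the cells of the block by inequalities $\langle p,x\rangle\leq b$
with $p\in\cO^3$ and $b\in\cO$. In passing from $a$ to $a_v$, we replace $b$ by
$\lambda b-\langle p,v\rangle$ and add the inequalities defining $Q$. Only finitely
many $p$ and $v$ occur. Since $|\iota(\lambda)|<1$, the other conjugates of $b$ remain
bounded. An inequality can be discarded unless its plane meets $Q$, and in that case
$b$ is bounded too. As $\cO$ is a lattice in $F\otimes_\Q\R$, finitely many
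inequalities suffice. Hence $\cA$ is finite.

Now take two intersecting tiles, and work in the frame of the smallest supertile of
the hierarchy that contains both. They descend from different children of it, and
they meet the boundaries of those children. So each is placed by a motion
\[
x\longmapsto\kappa\Bigl(x+\sum_{i=0}^{j-1}\lambda^iv^{(i)}\Bigr)+\lambda^jv,
\]
where $\kappa\in SO_3(F)$ and $v^{(i)},v\in\Z^3$ belong to fixed finite sets. The
translation parts have coordinates in a fixed fractional ideal, with bounded images
under the other embeddings. Their difference is bounded, because the tiles
intersect. It therefore takes only finitely many values.
\end{proof}

Let $\Omega^*$ be the set of tilings all of whose finite patches occur in
supertiles. It is a tiling space by Lemma \ref{FLC}, and $\sigma_0$ and $\sigma_1$ map
it into itself. Its relative orientations lie in $SO_3(F)$.

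\begin{lemma}\label{free}
The group $K$ acts freely on $\Omega^*$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\neq1$ fixes $T$. Then $\gamma$ has finite order, and it permutes
freely the tiles containing the origin. Realize these tiles in a supertile, and work
in the frame of the smallest supertile of the hierarchy containing them all. Their
common point $x$ lies on the boundaries of at least two children. So the set $O$ of
their orientations is the set of orientations of the children containing $x$, and
$\gamma O=O$.

If $1\in O$, then $\gamma\in O$. This is impossible, since $\beta$ and all
$\alpha\rho^k$ have infinite order. Hence the children containing $x$ are wedges of the
column, and $\gamma$ is a power of $\rho$. If $x$ is off the axis, then $O$ has the form
$\{\alpha\rho^k\}$ or $\{\alpha\rho^k,\alpha\rho^{k+1}\}$. If $x$ is on the axis, the
orientations of the marked tiles containing $x$ form a $\gamma$-invariant set of one
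of these two kinds. But no such set is invariant under a nontrivial power of $\rho$.
\end{proof}

For a composite $\sigma$ of $\sigma_0$'s and $\sigma_1$'s, let
$\Omega_\sigma\subset\Omega^*$ consist of the tilings whose finite patches occur, up
to rigid motion, in the supertiles $\sigma^j(Q)$. The following lemma is of a familiar
kind; compare \cite{Ra95}.

\begin{lemma}\label{ergodic}
The substitution $\sigma$ is primitive. The translation action on $\Omega_\sigma$ is
uniquely ergodic, minimal and free.
\end{lemma}

\begin{proof}
The rescaled iterated standard subdivisions of $Q$ consist of boxes whose diameters
tend to zero. So iterated standard subdivision of any cell produces a box
$\prod_i[0,t_i]$. Repeatedly taking the child with $v=0$ then produces $Q$. Thus every
prototile has $Q$ as a descendant. Since $Q$ is a child of itself, and $\sigma_0$ and
$\sigma_1$ have the same substitution matrix, $\sigma$ is primitive. Moreover $Q$ has
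children of type $Q$ with orientations $1$, $\alpha$ and $\beta$. Hence the types and
orientations of the tiles of $\sigma^j(a,\kappa)$ become dense in $\cA\times K$ as
$j\to\infty$, uniformly in $(a,\kappa)$.

For a real continuous function $h$ on $\cA\times K$, let $\Pi h(a,\kappa)$ be the
average of $h$ over the tiles of $\sigma(a,\kappa)$, weighted by volume. The sequence
$\Pi^jh$ is equicontinuous, and $\max\Pi^jh$ decreases to a number $c$. A limit point
$h_\infty$ satisfies $\max\Pi^jh_\infty=c$ for all $j\geq0$. For each $j$, it is
therefore equal to $c$ on all tiles of some $\sigma^j(a,\kappa)$. So $h_\infty=c$, and
$\Pi^jh\to c$ uniformly.

Let $f\in C(\Omega_\sigma)$. The average of $x\mapsto f(T-x)$ over a supertile of high
level is, up to a small error, a continuous function of the type and orientation of
that supertile. By the preceding paragraph, the averages over larger and larger
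supertiles converge uniformly to a constant. So do the averages over large cubes, and
this is unique ergodicity. The invariant measure is $K$-invariant by uniqueness, and it
then has full support by primitivity. Hence the action is minimal. Finally, a period
$v\neq0$ of one tiling would be a period of all of them. Every $\kappa v$ would then be a
period, which is absurd.
\end{proof}

Write $\Omega_0:=\Omega_{\sigma_0}$, and let $f_Q>0$ be the frequency of the tile $Q$ in
$\Omega_0$.

\begin{lemma}\label{ideal}
There is an integer $N\geq1$ such that $\cL(\Omega_0)\subset N^{-1}f_Q\cO$.
\end{lemma}

\begin{proof}
A collared tile is a tile together with the tiles meeting it. There are finitely many
up to rigid motion. Their frequencies $f_c$ form a Perron--Frobenius eigenvector, with
eigenvalue $\lambda^3$, of a primitive integer matrix. It is normalized by
$\sum_cf_c\operatorname{vol}(c)=1$, where $\operatorname{vol}(c)\in F$ is the volume of the
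central tile. Hence $f_c\in F$, and in particular $f_Q\in F$.

Let $f\in C(\Xi,\Z)$. For large $j$, the sum of $f$ over the tiles of $\sigma_0^j(t)$
depends only on the collared tile at $t$. So $\nu(f)\in\lambda^{-3j}\sum_c\Z f_c$. Since
$\lambda$ is a unit, $\cF(\Omega_0)$ lies in the fractional ideal $\sum_c\cO f_c$. Now apply
Theorem \ref{K3}.
\end{proof}

\subsection{The winding number of a junction}

We call a map on $\Omega^*$ \emph{local} if, for some $r$, its value at $T$ depends only on
the tiles of $T$ meeting the ball of radius $r$ about the origin.

\begin{lemma}\label{frame}
There is a smooth local map $U:\Omega^*\to SU(3)$ such that $U(\kappa T)=\kappa U(T)$ for
all $\kappa\in K\subset SU(3)$.
\end{lemma}

\begin{proof}
By Lemma \ref{free}, $\Omega^*\to\Omega^*/K$ is a principal bundle. Its base has dimension
three by Lemma \ref{base}, and $BSU(3)$ is $3$-connected. So the associated $SU(3)$-bundle
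is trivial, and there is a continuous equivariant map $U_0:\Omega^*\to SU(3)$.

The functions $T\mapsto\sum_{t\in T}\psi(t)$, with $\psi\in C_c^\infty(\cA\times G)$, are
smooth and local, and they separate points. By the Stone--Weierstrass theorem, $U_0$ is
uniformly close to a smooth local matrix-valued map $V$. Replace $V$ by
$\int_K\kappa^{-1}V(\kappa T)\,d\kappa$, and compose with the nearest-point retraction onto
$SU(3)$, which commutes with left multiplication.
\end{proof}

Fix such a map, and put $U_T(x):=U(T-x)$. If $g\in G$ has linear part $\kappa$, then
\begin{equation}\label{covariance}
U_{gT}(gx)=\kappa U_T(x).
\end{equation}
In particular the forms $U_T^*\eta$ are covariant under rigid motions. By \eqref{index},
their mean is a gap label of every tiling space contained in $\Omega^*$. The next lemma
computes a Wess--Zumino term in the sense of \cite{Wi83}.

\begin{lemma}\label{WZ}
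Let $Z$ be a solid circular cylinder with axis $\R e_3$ and top face $D$. Let
$V,V':Z\to SU(3)$ be smooth maps which agree on the bottom and on the side, and which
satisfy $V'(\rho x)=\rho V(x)$ for $x\in D$. Then
\[
\int_Z(V')^*\eta-\int_ZV^*\eta\in\pm\frac1q+\Z.
\]
\end{lemma}

\begin{proof}
Put $b:=V|_D$. On $\partial D$ we have $b(\rho x)=\rho b(x)$. The difference in question is
the integral of $\eta$ over a $3$-chain bounded by the two discs $b$ and $\rho b\rho^{-1}$,
glued along their common boundary. Since $\eta$ has integer periods, its class
$I(b)\in\R/\Z$ depends only on $b$. During a homotopy of $b$ that preserves the boundary
condition, the two discs sweep out chains with the same integral, because $\eta$ is
left-invariant. So $I(b)$ is invariant under such homotopies.

Any two maps $b$ are homotopic in this sense. Indeed, a boundary value amounts to a path
from some $g\in SU(3)$ to $\rho g$, and $SU(3)$ is $2$-connected. We may therefore assume
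that $b$ parametrizes a hemisphere in $SU(2)=S^3$ bounded by the great circle $SO(2)$. Left
multiplication by $\rho$ preserves this circle and turns the hemisphere through the angle
$2\pi/q$. The region between the two hemispheres has $1/q$ of the volume of $S^3$. Hence
$I(b)=\pm1/q$.
\end{proof}

\subsection{The counterexample}

Let $N$ be as in Lemma \ref{ideal}. Since $\lambda$ is a unit, there is a positive multiple
$n$ of $|\cA|!$ such that
\begin{equation}\label{congruence}
\lambda^{3n}-1\in Nq\,\cO.
\end{equation}
Put
\[
\sigma:=\sigma_0^{n-1}\circ\sigma_1,\qquad\Omega:=\Omega_\sigma.
\]
Thus the columns of every $n$th generation are twisted. Let $\mathrm{cs}\in\cL(\Omega)$ be
the mean of $U_T^*\eta$ for $T\in\Omega$.

\begin{theorem}\label{main}
The space $\Omega$ is a primitive substitution tiling space in $\R^3$, with finite local
complexity up to rigid motions. The translation action on it is free, minimal and
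uniquely ergodic. The order of the gap label $\mathrm{cs}$ in $\cL(\Omega)/\cF(\Omega)$ is
divisible by $q$. The exponent of $\cL(\Omega)/\cF(\Omega)$ is a multiple of $q$ and a divisor
of $8q$.
\end{theorem}

\begin{proof}
The first two assertions follow from Lemmas \ref{FLC} and \ref{ergodic}. The exponent divides
$4w(F)=8q$ by Lemma \ref{free} and Theorem \ref{K3} (2). It remains to show that
$k\cdot\mathrm{cs}=\nu(f)$, with $k\in\Z$ and $f\in C(\Xi,\Z)$, implies $q\mid k$.

Extend $f$ to a continuous integer-valued function on the transversal of $\Omega^*$. For
$T\in\Omega^*$, consider the signed measure
\[
\xi_T:=k\,U_T^*\eta-\sum_{t\in T}f(T,t)\,\delta_{x_t}
\]
on $\R^3$, where $x_t$ is the barycentre of $t$. It is covariant under rigid motions. There is
$r>0$ such that its restriction to any set is determined by the tiles within distance $r$
of that set. By assumption its mean is zero for $T\in\Omega$. Put $R:=r+3$, and recall that
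tiles have diameter less than $2$.

Choose $T_0\in\Omega_0$ containing the tile $(Q,1)$. Let $j_0$ be a large integer. For
$j>j_0$, we compare the tilings
\[
T:=\sigma^{j_0}\sigma_0^{(j-j_0)n}(T_0)\quad\text{and}\quad T':=\sigma^j(T_0)
\]
on the cube $\lambda^{jn}Q$. They have the same tiles, apart from marks. The marks differ only
along the axes of the columns whose parent cube has side $\lambda^{in}$, with $j_0<i\leq j$.
These columns are straight in $T$ and twisted in $T'$, and we call them large. The block is at
distance at least one from the boundary of $\lambda Q$. Hence the axes of the large columns
are at distance at least $\lambda^{j_0n}$ from one another and from the boundary of
$\lambda^{jn}Q$. For large $j_0$ we may therefore treat these columns separately.

We first check that all their junctions look alike. Consider a junction just before the final
application of $\sigma^{j_0}$. It is contained in $2q$ tiles. They are obtained from the wedges
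below and above it by taking, $(i-j_0)n-1$ times, the top child or the bottom child on the
axis. These two operations are self-maps of a subset of $\cA$, and $n$ is a multiple of
$|\cA|!$. So the result does not depend on $i$. The $2q$ tiles cover a ball of fixed radius
about the junction. For large $j_0$, it follows that the $10R$-neighbourhoods of all junctions
of large columns in $T$ are congruent, by motions that match the oriented axes. The same holds
in $T'$, where the junctions of one column are related by screw motions.

Let $Z$ be the cylinder of radius $R$ and height $2R$ centred at such a junction and coaxial
with its column. By the preceding paragraph, the number
\[
\vartheta:=\xi_{T'}(Z)-\xi_T(Z)
\]
is the same for all these junctions and for all $j$. To compute it, take the junction between
the layers $0$ and $1$, and move it to the origin, with axis $\R e_3$. Near the bottom and the
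side of $Z$, the tilings $T$ and $T'$ agree. Near the top, $T'$ agrees with $\rho T$. By
\eqref{covariance}, Lemma \ref{WZ} applies to $U_T$ and $U_{T'}$. As $f$ is integer-valued, we get
\begin{equation}\label{charge}
q\vartheta\in\pm k+q\Z.
\end{equation}

Outside the tubes of radius $R$ around the axes of the large columns, $\xi_T$ and $\xi_{T'}$
coincide. Remove the $q$ cylinders $Z$ from one tube. On what remains in the layers $0$ and $q$,
the two measures again coincide. On what remains in any other layer $l$, they differ by the
rotation $\rho^l$ about the axis, and so they have the same mass. Hence each large column changes
the total mass by exactly $q\vartheta$. If $N_i$ is the number of tiles of type $Q$ in
$\sigma_0^{in}(Q)$, we obtain
\begin{equation}\label{count}
\xi_{T'}(\lambda^{jn}Q)-\xi_T(\lambda^{jn}Q)=q\vartheta\sum_{i=j_0+1}^jN_{j-i}.
\end{equation}

Divide \eqref{count} by $\lambda^{3jn}$ and let $j\to\infty$. On $\lambda^{jn}Q$ the tiling $T'$
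agrees with a tiling in $\Omega$, so the first term tends to zero. The tiling $T$ is the image
under $\sigma^{j_0}$ of a tiling in $\Omega_0$. So $\lambda^{-3jn}\xi_T(\lambda^{jn}Q)$ tends to
$\lambda^{-3j_0n}\ell$, where
\[
\ell:=k\RS\left((U\circ\sigma^{j_0})^*[\eta]\right)-\nu(f')\in\cL(\Omega_0).
\]
Here $f'$ assigns to a tile $t$ of a tiling in $\Omega_0$ the sum of $f$ over $\sigma^{j_0}(t)$.
Finally, $\lambda^{-3in}N_i$ is at most one and tends to $f_Q$. Dominated convergence gives
\[
-\lambda^{-3j_0n}\ell=q\vartheta f_Q\sum_{i>j_0}\lambda^{-3in}
=q\vartheta f_Q\frac{\lambda^{-3j_0n}}{\lambda^{3n}-1}.
\]
By Lemma \ref{ideal} and \eqref{congruence},
\[
q\vartheta=-(\lambda^{3n}-1)\frac{\ell}{f_Q}\in q\,\cO.
\]
Since $q\vartheta$ is an integer, it lies in $q\Z$. By \eqref{charge}, $q$ divides $k$.
\end{proof}

\begin{remark}\label{hamiltonian}
The failure of GL is visible in an actual spectral gap. Write the class in $K_0(A_\Omega)$ with
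trace $\mathrm{cs}$ as $[p]-l[1]$, where $p$ is a projection in a matrix algebra over
$A_\Omega$. The trace of $1$ is the density of tiles, which lies in $\cF(\Omega)$. Choose a
self-adjoint element $H$ of finite range with $\|H-(1-2p)\|<1$. Then $0$ lies in a spectral gap
of $H$, and the spectral projection below $0$ is homotopic to $p$. The integrated density of
states in this gap is therefore congruent to $\mathrm{cs}$ modulo $\cF(\Omega)$.
\end{remark}

\begin{remark}
The group $\cF(\Omega)$ counts patches with a distinguished tile. In Theorem \ref{main} nothing
changes if one counts patches as sets. Indeed, the symmetry group of a finite patch is finite
and fixes a point. By Lemma \ref{free} it acts freely on the totally disconnected space of
tilings containing that patch. A clopen fundamental domain selects one distinguished tile in
each occurrence.
\end{remark}

\begin{thebibliography}{99}

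\bibitem{ADRS21} E. Akkermans, Y. Don, J. Rosenberg and C. L. Schochet,
\emph{Relating diffraction and spectral data of aperiodic tilings: towards a
Bloch theorem}, J. Geom. Phys. \textbf{165} (2021), 104217.

\bibitem{AAS14} P. Antonini, S. Azzali and G. Skandalis, \emph{Flat bundles,
von Neumann algebras and $K$-theory with $\R/\Z$-coefficients}, J. K-Theory
\textbf{13} (2014), 275--303.

\bibitem{BDHS10} M. Barge, B. Diamond, J. Hunton and L. Sadun, \emph{Cohomology
of substitution tiling spaces}, Ergodic Theory Dynam. Systems \textbf{30}
(2010), 1607--1627.

\bibitem{BBG06} J. Bellissard, R. Benedetti and J.-M. Gambaudo, \emph{Spaces of
tilings, finite telescopic approximations and gap-labeling}, Comm. Math. Phys.
\textbf{261} (2006), 1--41.

\bibitem{BHZ00} J. Bellissard, D. J. L. Herrmann and M. Zarrouati, \emph{Hulls
of aperiodic solids and gap labeling theorems}, Directions in mathematical
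quasicrystals, Amer. Math. Soc., 2000, 207--258.

\bibitem{BKL01} J. Bellissard, J. Kellendonk and A. Legrand, \emph{Gap-labelling
for three-dimensional aperiodic solids}, C. R. Acad. Sci. Paris S\'er. I Math.
\textbf{332} (2001), 521--525.

\bibitem{BO03} M.-T. Benameur and H. Oyono-Oyono, \emph{Gap-labelling for
quasi-crystals (proving a conjecture by J. Bellissard)}, Operator algebras and
mathematical physics, Theta, Bucharest, 2003, 11--22.

\bibitem{BG03} R. Benedetti and J.-M. Gambaudo, \emph{On the dynamics of
$\mathbb{G}$-solenoids. Applications to Delone sets}, Ergodic Theory Dynam.
Systems \textbf{23} (2003), 673--691.

\bibitem{BY94} A. Borel and J. Yang, \emph{The rank conjecture for number
fields}, Math. Res. Lett. \textbf{1} (1994), 689--699.

\bibitem{CS85} J. Cheeger and J. Simons, \emph{Differential characters and
geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985, 50--80.

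\bibitem{CS74} S.-S. Chern and J. Simons, \emph{Characteristic forms and
geometric invariants}, Ann. of Math. \textbf{99} (1974), 48--69.

\bibitem{Co81} A. Connes, \emph{An analogue of the Thom isomorphism for crossed
products of a $C^*$-algebra by an action of $\R$}, Adv. Math. \textbf{39}
(1981), 31--55.

\bibitem{CR98} J. H. Conway and C. Radin, \emph{Quaquaversal tilings and
rotations}, Invent. Math. \textbf{132} (1998), 179--188.

\bibitem{DHK91} R. G. Douglas, S. Hurder and J. Kaminker, \emph{Cyclic cocycles,
renormalization and eta-invariants}, Invent. Math. \textbf{103} (1991),
101--179.

\bibitem{FR08} N. P. Frank and E. A. Robinson, Jr., \emph{Generalized
$\beta$-expansions, substitution tilings, and local finiteness}, Trans. Amer.
Math. Soc. \textbf{360} (2008), 1163--1177.

\bibitem{GW81} J. Goldstone and F. Wilczek, \emph{Fractional quantum numbers on
solitons}, Phys. Rev. Lett. \textbf{47} (1981), 986--989.

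\bibitem{Gr91} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory},
J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem{HW21} J. Hunton and J. J. Walton, \emph{Aperiodicity, rotational tiling
spaces and topological space groups}, Adv. Math. \textbf{388} (2021), 107855.

\bibitem{HT09} K. Hutchinson and L. Tao, \emph{The third homology of the special
linear group of a field}, J. Pure Appl. Algebra \textbf{213} (2009),
1665--1680.

\bibitem{KP03} J. Kaminker and I. Putnam, \emph{A proof of the gap labeling
conjecture}, Michigan Math. J. \textbf{51} (2003), 537--546.

\bibitem{KP06} J. Kellendonk and I. F. Putnam, \emph{The Ruelle--Sullivan map
for actions of $\R^n$}, Math. Ann. \textbf{334} (2006), 693--711.

\bibitem{Le89} M. Levine, \emph{The indecomposable $K_3$ of fields}, Ann. Sci.
\'Ecole Norm. Sup. \textbf{22} (1989), 255--344.

\bibitem{LRT24} J. Liu, J. Rosenberg and R. Trevi\~no, \emph{New results on
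tilings via cup products and Chern characters on tiling spaces},
arXiv:2409.18789.

\bibitem{Ma26} H. Matui, \emph{HK and GL}, arXiv:2607.00577.

\bibitem{MS90} A. S. Merkurjev and A. A. Suslin, \emph{The group $K_3$ for a
field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{54} (1990), 522--545.

\bibitem{MS06} C. C. Moore and C. L. Schochet, \emph{Global analysis on foliated
spaces}, second edition, Cambridge University Press, 2006.

\bibitem{Mo09} H. Moustafa, \emph{PV cohomology of pinwheel tilings, their
integer group of coinvariants and gap-labelling}, arXiv:0906.2107.

\bibitem{Mo10} H. Moustafa, \emph{An index theorem to solve the gap-labeling
conjecture for the pinwheel tiling}, arXiv:1001.4202.

\bibitem{Ra94} C. Radin, \emph{The pinwheel tilings of the plane}, Ann. of Math.
\textbf{139} (1994), 661--702.

\bibitem{Ra95} C. Radin, \emph{Space tilings and substitutions}, Geom. Dedicata
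\textbf{55} (1995), 257--264.

\bibitem{Su90} A. A. Suslin, \emph{$K_3$ of a field, and the Bloch group}, Trudy
Mat. Inst. Steklov. \textbf{183} (1990), 180--199.

\bibitem{We13} C. A. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer.
Math. Soc., 2013.

\bibitem{Wi83} E. Witten, \emph{Global aspects of current algebra}, Nuclear
Phys. B \textbf{223} (1983), 422--432.

\end{thebibliography}

\end{document}
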